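\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{times,amsmath,amssymb,amsthm,paralist}
\usepackage[colorlinks=true]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\newtheorem{algorithm}{Algorithm}

\newcommand{\proba}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\rt}{rt}

\begin{document}
\title{Reset words of length $O(\sqrt n)$ in random automata}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Consider a uniform random automaton with $n$ states on a fixed alphabet of at least two letters. We prove that with high probability it has a reset word of length at most $3.17\sqrt n$, and that the same bound holds for the mean length of its shortest reset word. This is the order of magnitude predicted by Kisielewicz, Kowalski and Szyku\l a.
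\end{abstract}

\section{Introduction}
One of the oldest questions on finite automata asks how many inputs are needed to bring a machine to a known state when its initial state is unknown. \v Cern\'y's conjecture \cite{Cerny} says that for $n$ states, $(n-1)^2$ inputs suffice whenever the task is possible. Automata that need so many are rare, and a typical automaton can be reset much faster.

Fix an alphabet of $\sigma\geq 2$ letters, two of which are called $a$ and $b$. The random automaton $\A_n$ has states $[n]=\{1,\dots,n\}$, and its $\sigma n$ transitions $x\mapsto xc$, one for each state $x$ and letter $c$, are independent and uniform in $[n]$. Words are read from left to right, and we write $Sw=\{xw:x\in S\}$. A \emph{reset word} is a word $w$ with $\#([n]w)=1$. Let $\rt(\A_n)$ be the length of a shortest reset word, or $\infty$ if there is none.

Cameron \cite{Cameron} conjectured that $\rt(\A_n)<\infty$ with high probability. This was proved by Berlinkov \cite{Berlinkov} and by Nicaud \cite{Nicaud}, who obtained the bound $O(n\log^3 n)$. From exact computations, Kisielewicz, Kowalski and Szyku\l a \cite{KKS} predicted a mean of order $\sqrt n$, close to $2.5\sqrt{n-5}$ when $\sigma=2$. Chapuy and Perarnau \cite{CP} then proved that $\rt(\A_n)=O(\sqrt n\log n)$ with high probability. Martinsson \cite{Martinsson} improved this to $O(\eps^{-1}\sqrt{n\log n})$ with probability $1-\eps$. For the mean, Berlinkov and Szyku\l a \cite{BS} proved the bound $n^{3/2+o(1)}$. To our knowledge these last two bounds are the best known.

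Here we reach the predicted order, both in probability and in mean. Logarithms are natural unless a base is shown. Let
\[ \psi(\theta):=\theta-1+e^{-\theta},\qquad c_\sigma:=\sqrt{\frac{2}{\log\sigma}}\int_0^\infty e^{-\theta/2}\sqrt{\psi(\theta)}\,d\theta .\]
We check in Section \ref{2.1} that $c_\sigma\leq c_2<3.17$.

\begin{theorem}\label{Thm1} For every $c>c_\sigma$, as $n\to\infty$, $\proba(\rt(\A_n)\leq c\sqrt n)\to1$.
\end{theorem}
\begin{theorem}\label{Thm2} As $n\to\infty$, $\E[\rt(\A_n)\mid \rt(\A_n)<\infty]\leq (c_\sigma+o(1))\sqrt n$.
\end{theorem}

Parts of the method parallel Blanc-Renaudie's work \cite{BR} on long paths in the critical random digraph. There, a logarithmic loss is avoided by splitting the digraph into a tree and independent extra edges, covering the tree with few branches, and applying a separate union bound at each scale. This chaining argument, which goes back to Aldous \cite{Aldous}, is combined with a long path probability and a count of disjoint occurrences. For us the letter $a$ is the tree and the letter $b$ supplies the extra edges. The analog of the long path probability is Lemma \ref{Long}, a covering and a two-scale union bound are in Section \ref{2.3}, and disjoint occurrences are counted in Section \ref{Sec:Tuple}. As in \cite{Nicaud,Martinsson} our word starts with a power of $a$, and as in \cite{Martinsson} it ends by merging pairs one at a time. The new part lies in between, where about $\sqrt n$ states are merged at a bounded average cost each.

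We do not prove a matching lower bound, and we do not expect $c_\sigma$ to be optimal. Treating the successive letters of a word as independent maps and counting words suggests the constant $\pi/\sqrt{2\log\sigma}$, which is about $2.67$ for $\sigma=2$. This is only a heuristic.

\paragraph{Plan of the paper} In Section \ref{Sec:Reduction} we deduce both theorems from a result on random tuples of states and a result on pairs of states. The first is proved in Section \ref{Sec:Tuple} and the second in Section \ref{Sec:Pairs}.

\section{Reduction to a random tuple problem}\label{Sec:Reduction}
Throughout, $n$ is large and $L:=\lceil\log n\rceil$. An event holds \emph{with overwhelming probability} (w.o.p.) if it fails with probability $O(n^{-A})$ for every fixed $A$. We often reveal transitions adaptively. Given those revealed so far, the others are independent and uniform.

\subsection{The price of a merge, and why it implies Theorems \ref{Thm1} and \ref{Thm2}}\label{2.1}
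We say that $S\subset[n]$ has \emph{price at most} $P$ if some word $w$ satisfies
\[ \#(Sw)<\#S\qquad\text{and}\qquad |w|\leq P\cdot(\#S-\#(Sw)).\]
Let $Y_k$ be the number of states that appear at least twice among $k$ independent uniform states. Put independent copies of $Y_k$ on the non-root vertices of the $\sigma$-ary tree of depth $d$. Let $G(k,d)$ be the largest sum along a path from the root to a leaf, and let $\mu(k,d):=\E[G(k,d)]$.

\begin{proposition}\label{Price} Fix $\eps\in(0,1/2)$ and $C>0$. W.o.p., for all integers $k,d$ such that
\begin{equation}\label{range} \sqrt n/L^C\leq k\leq C\sqrt n,\qquad 1\leq d\leq C\log L,\qquad \mu(k,d)\geq1/2,\end{equation}
every set of at least $(1+\eps)k$ states has price at most $\frac{1+\eps}{1-\eps}\cdot\frac{d}{\mu(k,d)}$.
\end{proposition}

For smaller sets we use the next result. It is a variant of Martinsson's lemma on pairs \cite{Martinsson}, with longer words but with an error probability small enough for Theorem \ref{Thm2}. A non-empty set $Z$ is \emph{closed} if $Zc\subset Z$ for every letter $c$.

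\begin{proposition}\label{Pairs} With probability $1-O(n^{-3})$, either there is a closed set of at most $5$ states, or for all $x,y\in[n]$ there is a word $w$ with $xw=yw$ and $|w|\leq 2L^{30}$.
\end{proposition}

The beginning of the word is handled by the following classical estimate.

\begin{lemma}\label{Long} For every $j\geq1$, $\E[\#([n]a^j)]\leq 2n/j+j$.
\end{lemma}
\begin{proof} A state $z\in[n]a^j$ lies on an $a$-cycle of length at most $j$, or is the end of a self-avoiding $a$-path of length $j$. The first event has probability at most $j/n$.

For the second, explore the iterated preimages of $z$ generation by generation, ignoring the transition out of $z$. If the current generation has size $g$, and $m$ states are not in earlier generations, then the next generation has size $g'\sim\mathrm{Bin}(m-g,g/m)$. Since $\log(1-y)\geq-y/(1-y)$, for $\alpha\in[0,1]$,
\[ \E[(1-\alpha)^{g'}]=(1-\alpha g/m)^{m-g}\geq e^{-\alpha g}.\]
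Let $\alpha_0=1$ and $\alpha_{i+1}=1-e^{-\alpha_i}$. By induction, the $i$-th generation after one of size $g$ is empty with probability at least $(1-\alpha_i)^g$. So the second event has probability at most $\alpha_j$. Finally $1-e^{-\alpha}\leq 2\alpha/(2+\alpha)$ gives $1/\alpha_{i+1}\geq1/\alpha_i+1/2$, hence $\alpha_j\leq2/j$.
\end{proof}

\begin{proof}[Proof of Theorems \ref{Thm1} and \ref{Thm2} given Propositions \ref{Price} and \ref{Pairs}]
We first estimate $\mu$. Put independent Poisson$(\lambda)$ weights on the infinite $\sigma$-ary tree. By the Hammersley--Kingman--Biggins theorem \cite{Biggins}, the largest sum along a path of length $d$ from the root, divided by $d$, converges almost surely to the solution $\rho>\lambda$ of
\[ \rho\log(\rho/\lambda)-\rho+\lambda=\log\sigma.\]
For $x>0$ take $\lambda=x^2/2$ and let $f(x):=1/\rho$. As in the birthday problem, $Y_{\lfloor x\sqrt n\rfloor}$ converges in law to Poisson$(x^2/2)$. Fix $\eps\in(0,1/2)$. By Fatou's lemma, used twice, for every $x>0$ there is $d$ such that for large $n$,
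\begin{equation}\label{speed} \mu(\lfloor x\sqrt n\rfloor,d)\geq\max\big(1/2,\ (1-\eps)d/f(x)\big).\end{equation}
With $\theta=\log(\rho/\lambda)$ we have $f(x)=\psi(\theta)/\log\sigma$ and $x^2e^\theta\psi(\theta)=2\log\sigma$. So $f$ decreases continuously from $\infty$ to $0$. Computing the area under its graph by horizontal slices, then integrating by parts,
\[ \int_0^\infty f(x)\,dx=\sqrt{\frac2{\log\sigma}}\int_0^\infty e^{-\theta/2}\frac{\psi'(\theta)}{\sqrt{\psi(\theta)}}\,d\theta=c_\sigma.\]

We next bound the prices. Let $g(x):=\frac{1+\eps}{(1-\eps)^2}f\big(x/(1+\eps)^2\big)$, so that $\int_0^\infty g=c_\sigma+O(\eps)$. Fix $K>1$ with $g(K)\leq\eps^3$, and $\delta\in(0,1/2)$ with $\int_0^\delta\log(1/x)\,dx\leq\eps$. We work on the event of Proposition \ref{Price} with $C=\max(K,100)$. Let $S$ be a set of $x\sqrt n$ states.
\begin{compactitem}
\item If $x\geq\delta$, apply \eqref{speed} at the largest integer power of $1+\eps$ not exceeding $\min(x,K)/(1+\eps)$. Only finitely many powers occur. So $S$ has price at most $g(\min(x,K))$.
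\item If $L^{-31}\leq x<\delta$, take $k=\lfloor\#S/2\rfloor$ and $d=\lceil\log_2(10/x^2)\rceil$. Then $\proba(Y_k=0)\leq e^{-k(k-1)/2n}\leq e^{-x^2/10}$, so $\mu(k,d)\geq\proba(G(k,d)\geq1)\geq1-1/e$. So $S$ has price at most $6d\leq C_0\log(1/x)$, for an absolute constant $C_0$.
\end{compactitem}
In both cases the price is at most $P(x):=g(\min(x,K))+C_0\log(1/x)\mathbf 1_{x<\delta}$, and $P$ is non-increasing.

Let $j=\lceil\eps\sqrt n\rceil$ and $\xi=\#([n]a^j)/\sqrt n$. By Lemma \ref{Long}, $\E[\xi]\leq3/\eps$. Read $a^j$, then repeatedly read a word that realizes the above price for the current image. Going from $x\sqrt n$ to $x'\sqrt n$ states takes at most $\sqrt n\int_{x'}^xP$ letters. Summing, we get a word $w_0$ with
\begin{equation}\label{w0} \#([n]w_0)<\sqrt n/L^{31},\qquad |w_0|\leq j+\sqrt n\int_0^\xi P\leq\big(c_\sigma+O(\eps)+\eps^3\xi\big)\sqrt n .\end{equation}

A closed set of at most $5$ states exists with probability at most $\sum_{i=1}^5\binom ni(i/n)^{2i}=O(1/n)$. If there is none, then on the event of Proposition \ref{Pairs} the states of $[n]w_0$ can be merged with $2\sqrt n/L$ more letters. Since $\proba(\eps^3\xi>\eps)\leq3\eps$ and $\eps$ is arbitrary, Theorem \ref{Thm1} follows.

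Two more cases matter for Theorem \ref{Thm2}. Suppose first that $\rt(\A_n)<\infty$ and that $Z$ is closed with $\#Z\leq5$. Then every state can be led into $Z$ with at most $n$ letters, and $Z$ can be sent to a single state with at most $2^5$ letters. So $\rt(\A_n)\leq|w_0|+n^{3/2}/L^{31}+2^5$. As this case has probability $O(1/n)$, it adds $o(\sqrt n)$ to the mean.

Suppose next that the event of Proposition \ref{Price} or \ref{Pairs} fails. This has probability $O(n^{-3})$, and merging one pair at a time shows that $\rt(\A_n)\leq n^3$ whenever it is finite. So this case adds $O(1)$. By \eqref{w0}, we get $\E[\rt(\A_n)\mathbf 1_{\rt(\A_n)<\infty}]\leq(c_\sigma+O(\eps))\sqrt n$, and $\proba(\rt(\A_n)<\infty)\to1$ by Theorem \ref{Thm1}.
\end{proof}

\begin{remark} The bound $c_2<3.17$ follows from the Cauchy--Schwarz inequality:
\[ \Big(\int_0^\infty e^{-\theta/2}\sqrt{\psi(\theta)}\,d\theta\Big)^2\leq\int_0^\infty\theta e^{-3\theta/5}d\theta\int_0^\infty\frac{\psi(\theta)}{\theta}e^{-2\theta/5}d\theta=\frac{25}9\Big(\frac52-\log\frac72\Big)<3.47.\]
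\end{remark}

\subsection{The scattering exploration}\label{2.2}
We now reveal the map $a$, and use the independent map $b$ to turn given states into many uniform ones. The \emph{fibers} of a word $v$ are the sets $\{x:xv=z\}$, $z\in[n]$. Set $h:=L^3$ and $J:=L^{30}$. We say that $a$ is \emph{tame} if its fibers have size at most $L^{19}$, it has fewer than $L$ cycles of length at most $h$, and $\#([n]a^J)\leq3n/J$.

\begin{lemma}\label{Tame} W.o.p., all words of length at most $L^6$ have fibers of size at most $L^{19}$, and $a$ is tame.
\end{lemma}
\begin{proof} Let $m=L^6$, $B=m(m+1)^2$, and fix $v$ with $|v|\leq m$. Reveal one after the other the paths reading $v$ from $m$ independent uniform states. A path first meets the earlier paths either at its start or through a newly revealed transition. So it meets them with conditional probability at most $B/n$. Hence
\[ \E\sum_z\big(\#\{x:xv=z\}/n\big)^m\leq(B/n)^{m-1}.\]
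By Markov's inequality, $v$ has a fiber larger than $2\sigma B\leq L^{19}$ with probability at most $n(2\sigma)^{-m}$. There are at most $2\sigma^m$ words, which proves the first claim.

Distinct $a$-cycles are disjoint, so the probability that $L$ of them have length at most $h$ is at most $(\sum_{i\leq h}1/i)^L/L!$. This is smaller than any power of $n$. Lastly, the $a$-walks of length $J$ that use a given transition have at most $J$ endpoints. So changing one transition changes $\#([n]a^J)$ by at most $J$. By Lemma \ref{Long} and McDiarmid's inequality, $\proba(\#([n]a^J)>3n/J)\leq\exp(-n/(2J^4))$.
\end{proof}

For a binary string $u$, let $\hat u$ be the word obtained by substituting $b$ for $0$ and $ba$ for $1$. The \emph{position} of a pair $(z,u)$ is the state $z\hat u$.

\begin{algorithm}\label{Scatter} \emph{Scattering of distinct roots $z_1,\dots,z_m$ to depth $D$.} The map $a$ is known. The map $b$ has been revealed on a set $R$ that contains no root. Mark the states of $R$, and treat each root $z$ in turn:
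\begin{compactitem}
\item If $z$ is marked, skip it. Otherwise mark $z$ and declare $(z,\emptyset)$ alive.
\item For each alive $(z,u)$ with $|u|<D$, in breadth-first order, reveal $y=z\hat ub$. If $y$ and $ya$ are distinct and unmarked, mark both and declare $(z,u0)$ and $(z,u1)$ alive.
\end{compactitem}
\end{algorithm}

A \emph{leaf} is an alive pair $(z,u)$ with $|u|=D$. By construction alive pairs have distinct positions outside $R$. So each $y$ is uniform given the past, and at the end \emph{the $b$-transitions out of the positions of the leaves are still unrevealed}. We call a root \emph{poor} if it has fewer than $(1-1/L)2^D$ leaves. Skipped roots are poor.

\begin{lemma}\label{Poor} Suppose that $a$ is tame and $D\leq2L$, and let $q=\#R+m2^{D+1}$. For every integer $s\geq1$, the conditional probability that at least $3s$ roots are poor is at most $2\big(L^{22}mq/(ns)\big)^s$.
\end{lemma}
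\begin{proof} At most $q$ states are marked and at most $q$ transitions are revealed. For each new $y$, the probability that $y$ or $ya$ is a root is at most $2L^{19}m/n$. If $2s$ roots are skipped then this happens at least $s$ times, which has probability at most $\binom qs(2L^{19}m/n)^s$.

For each new $y$, the probability that $y=ya$, or that $y$ or $ya$ is marked, is at most $3L^{19}q/n$. So for a root that is not skipped, the expected proportion of missing leaves is at most $3DL^{19}q/n$. By Markov's inequality this root is poor with probability at most $6L^{21}q/n$, given the treatment of the earlier roots. Hence $s$ such roots are poor with probability at most $\binom ms(6L^{21}q/n)^s$. We conclude with $\binom is\leq(ei/s)^s$.
\end{proof}

\subsection{The same problem for a random tuple, and why it implies Proposition \ref{Price}}\label{2.3}
Fix $\eps,C$, and integers $k,d$ satisfying \eqref{range}. All estimates below are uniform in $k,d$, which take at most $n$ pairs of values, so it suffices to prove Proposition \ref{Price} for this pair. Write $\mu=\mu(k,d)$. Counting disjoint pairs gives $\proba(Y_k\geq y)\leq C^{2y}/y!$. So $\E[e^{G(k,d)}]\leq\sigma^d\E[e^{Y_k}]^d=e^{O(d)}$, and
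\begin{equation}\label{moment} \E[G(k,d)^2]=O(d^2).\end{equation}
We use the parameters
\[ t:=L^4,\quad \ell:=dt+L,\quad r:=\lceil(1-\eps)\mu t\rceil,\quad N:=\lceil n^{0.1}\rceil,\quad k_1:=\lceil(1+\eps/2)k\rceil .\]

A \emph{witness of size $m$} for a tuple $X\in[n]^{k_1}$ is a word $w$ with $|w|\leq\ell$, together with $m$ disjoint pairs of indices $\{i,i'\}$ such that $X_iw=X_{i'}w$. It \emph{avoids} $Q\subset[n]$ if none of these $2m$ paths reads $b$ from a state of $Q$. Let $p(Q)$ be the proportion of tuples with no witness of size $r$ avoiding $Q$. Note that $p(Q)$ does not depend on the $b$-transitions out of $Q$.

\begin{proposition}\label{Tuple} W.o.p., $p(Q)\leq e^{-N/5}$ for every $Q\subset[n]$ with $\#Q\leq n^{0.95}$.
\end{proposition}

\begin{proof}[Proof of Proposition \ref{Price} given Proposition \ref{Tuple}]
Let $k_2=\lceil(1+\eps)k\rceil$ and $k'=\lceil3k_2/L\rceil$. We show that w.o.p., for every $S$ with $\#S=k_2$, there is a word $w$ with
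\begin{equation}\label{goal} |w|\leq(1+\eps)dt\qquad\text{and}\qquad\#(Sw)\leq\#S-r.\end{equation}
This is enough, since $w$ then satisfies \eqref{goal} for all supersets of $S$. By Lemma \ref{Tame} we may assume that $a$ is tame.

\emph{Covering by few branches.} For any set $S$ let $B(S):=\bigcup_{0\leq i<h}Sa^i$. When $\#S=k_2$, let $\nu(z):=\#\{0\leq i<h:z\in Sa^i\}$. We claim that there is a set $S'$ of $k'$ states such that
\begin{equation}\label{cover} \nu(z)\leq L^2\quad\text{for every }z\notin B(S').\end{equation}
Put in $S'$ the states on $a$-cycles of length at most $h$. There are at most $L^4\leq k_2/L$ of them. Then add each state of $S$ independently with probability $1/L$. A state $z$ off these cycles with $\nu(z)>L^2$ lies in $B(\{x\})$ for more than $L^2$ distinct $x\in S$. So it is missed by $B(S')$ with probability at most $e^{-L}\leq1/n$, and there are $o(n)$ such states. Also, with probability at least $1/2$ we add at most $2k_2/L$ states. So some outcome satisfies \eqref{cover} with $\#S'\leq k'$, and we complete it arbitrarily.

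\emph{A union bound at each of the two scales.} Choose $D$ with $n^{0.42}\leq2^D<2n^{0.42}$. For every pair $(S,S')$ of sets of sizes $k_2$ and $k'$, consider a separate run of Algorithm \ref{Scatter} with $R=\emptyset$. Its roots are the states of $B(S')$ in increasing order, followed by those of $B(S)\setminus B(S')$ in increasing order. Here $q\leq n^{0.92+o(1)}$.

The treatment of the roots in $B(S')$ does not depend on $S$. By Lemma \ref{Poor} with $m\leq hk'$ and $s=40k'$, at least $120k'$ of them are poor with probability at most $2n^{-0.07s}=2n^{-2.8k'}$. There are at most $n^{k'}$ sets $S'$. Similarly, with $m\leq 2hk_2$ and $s=40k_2$, the whole run has at least $120k_2$ poor roots with probability at most $2n^{-2.8k_2}$. There are at most $n^{2k_2}$ pairs $(S,S')$. So w.o.p., in every run,
\begin{equation}\label{few} \text{at most $120k'$ roots of $B(S')$, and at most $120k_2$ roots in all, are poor.}\end{equation}

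Call a run \emph{successful} if there are $i<h$ and $2^{D-1}$ strings $u\in\{0,1\}^D$, each having at least $k_1$ leaves $(z,u)$ with $z\in Sa^i$. Given $S$, take $S'$ satisfying \eqref{cover}. Under \eqref{few},
\[ \sum_{i<h}\#\{z\in Sa^i:z\text{ is poor}\}=\sum_{z\text{ poor}}\nu(z)\leq120k'h+120k_2L^2=O(hk/L).\]
So for some $i<h$, the set $Sa^i$ contains $O(k/L)$ poor roots. If $\#(Sa^i)\leq k_2-r$, then $w=a^i$ satisfies \eqref{goal}. Otherwise $\#(Sa^i)=k_2-o(k)$, as $r=O(dt)$ by \eqref{moment}. On average over $u\in\{0,1\}^D$, only $O(k/L)$ states $z\in Sa^i$ are such that $(z,u)$ is not a leaf. Since $k_2-k_1\geq\eps k/2-1$, Markov's inequality shows that the run is successful.

\emph{Using the unrevealed transitions.} Fix any pair $(S,S')$. If its run is successful, choose by a fixed rule such an $i$, such strings, and $k_1$ such leaves for each string. Let $Q$ be the set of positions of the chosen leaves, so $\#Q\leq n^{0.95}$. Now reveal the whole automaton except the $b$-transitions out of $Q$. This determines $p(Q)$.

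For each chosen $u$, list the states $z\hat ub$ over its chosen leaves. Given what has been revealed, these are $2^{D-1}$ independent uniform tuples. So the probability that the run is successful, that $p(Q)\leq e^{-N/5}$, and that none of these tuples has a witness of size $r$, is at most
\[ \exp(-2^{D-1}N/5)\leq\exp(-n^{0.52}/10).\]
There are at most $\exp(n^{0.5+o(1)})$ pairs $(S,S')$. So by Proposition \ref{Tuple}, w.o.p.\ every successful run yields a tuple with a witness of size $r$. If $u$ is its string and $v$ is the word of the witness, then $w=a^i\hat ubv$ satisfies $\#(Sw)\leq\#S-r$. Moreover $|w|\leq h+2D+1+\ell\leq(1+\eps)dt$. This proves \eqref{goal}.
\end{proof}

\section{Proof of Proposition \ref{Tuple}}\label{Sec:Tuple}
We keep the notation of Section \ref{2.3}. Let $X$ be uniform in $[n]^{k_1}$ and independent of $\A_n$. Let $s:=\lfloor\eps\mu t/3\rfloor$, so that $s\geq\eps t/7$ and $r+s\leq(1-\eps/2)\mu t$.

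There are too many sets $Q$ for a union bound. Instead we find many disjoint witnesses that are slightly larger than needed, and show that a given $Q$ is very unlikely to damage all of them.

\begin{lemma}\label{Many} With probability at least $1-2e^{-N/2}$ over $(\A_n,X)$, the tuple $X$ has $N$ witnesses of size $r+s$ that use pairwise disjoint sets of indices.
\end{lemma}
\begin{proof} We process some words one at a time, each at most once and after its prefixes. All indices are initially active. To process $v$, we reveal and record the state $X_iv$ for each active $i$. Then, whenever two different records $(i,v')\neq(i',v'')$ hold the same state, we deactivate both $i$ and $i'$.

When a word $vc$ is about to be processed, each state $X_iv$ with $i$ active has been recorded only once. So these states are distinct and their $c$-transitions are unrevealed. Hence the new records are independent and uniform. Let the \emph{weight} of $vc$ be the number of states taken at least twice by the new records of the first $k$ active indices. If fewer than $k$ indices are active, use an independent copy of $Y_k$ instead. In the order of processing, the weights are then independent copies of $Y_k$.

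Process all words of length at most $\lceil\log_\sigma(4N)\rceil\leq L$, and select $4N$ of the longest. From each selected word, repeat $t$ times the following step: process all extensions of the current word by at most $d$ letters, then move to an extension by $d$ letters with the largest sum of weights. We get $4N$ words of length at most $\ell$. Their scores are independent, and each is a sum of $t$ independent copies of $G(k,d)$. By \eqref{moment} and Chebyshev's inequality, each score is at least $r+s$ with probability at least $1/2$. By Hoeffding's inequality, at least $N$ scores reach $r+s$ with probability at least $1-e^{-N/2}$.

The number of records is at most some deterministic $M=O(k_1Nt\sigma^d)\leq n^{0.6+o(1)}$. When records are revealed one by one, each repeats an earlier state with conditional probability at most $M/n$, and each repeat deactivates at most two more indices. Since $M^2/n\leq n^{0.2+o(1)}$ and $k\geq n^{0.5-o(1)}$, the probability of more than $\eps k/4$ repeats is at most $e^{-N}$.

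Outside this event at least $k$ indices always remain active. Then each unit of weight of a word gives a pair of indices that is merged by this word, and so by its extensions. Both indices are deactivated at once, so all these pairs are disjoint. Thus each score of at least $r+s$ gives a witness as required.
\end{proof}

\begin{proof}[Proof of Proposition \ref{Tuple}] By Markov's inequality, w.o.p.\ the event of Lemma \ref{Many} has conditional probability at least $1-e^{-N/4}$ given $\A_n$. Fix an automaton with this property and with the fiber bound of Lemma \ref{Tame}, and fix $Q$ with $\#Q\leq n^{0.95}$. Only $X$ is now random.

For $|w|\leq\ell\leq L^6$, call $(x,y)\in[n]^2$ \emph{spoiled for $w$} if $xw=yw$ and the path reading $w$ from $x$ or from $y$ visits $Q$. At most $(\ell+1)L^{19}\#Q$ states have a path that visits $Q$, and each has at most $L^{19}$ partners. So
\begin{equation}\label{spoil} \sum_{i<i'}\proba\big((X_i,X_{i'})\text{ is spoiled for }w\big)\leq\frac{k_1^2}{n^2}\cdot2(\ell+1)L^{38}n^{0.95}\leq n^{-0.04}.\end{equation}

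Suppose that $X$ has the $N$ witnesses of Lemma \ref{Many}, but no witness of size $r$ avoiding $Q$. Then each of these witnesses contains $s$ spoiled pairs, and these $Ns$ pairs are disjoint. Disjoint pairs of coordinates of $X$ are independent. So by \eqref{spoil} and a union bound over the $N$ words and the $Ns$ pairs, this has probability at most
\[ \big(2\sigma^\ell n^{-0.04s}\big)^N\leq e^{-N},\]
where we used $s\geq\eps t/7$ and $\ell=O(t\log L)$. Hence $p(Q)\leq e^{-N/4}+e^{-N}\leq e^{-N/5}$.
\end{proof}

\section{Proof of Proposition \ref{Pairs}}\label{Sec:Pairs}
Fix $x\neq y$. By a union bound it suffices to show that, with probability $1-O(n^{-5})$, there is a closed set of at most $5$ states or a word of length at most $2L^{30}$ merging $x$ and $y$. We first look for many images of $(x,y)$ at which $b$ is unrevealed, and then scatter them.

Put tokens on $x$ and $y$, and move both by reading letters, revealing only the transitions they use. A newly revealed transition is a \emph{hit} if it leads to a state already visited. Let $\deg(z)$ be the number of revealed transitions out of $z$. A visited state is \emph{open} if $\deg(z)=0$ and \emph{full} if $\deg(z)=\sigma$. Let $V$, $H$ and $O$ be the numbers of visited states, hits and open states, and let $F:=\sum_z\max(\deg(z)-1,0)$.

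The number of revealed transitions equals both $V-2+H$ and $V-O+F$. Every open state carries a token, so $O\leq2$, and therefore $F\leq H$. Also, there are at most $F$ full states.

\begin{algorithm}\label{Walk} \emph{Moving two tokens.} Repeat the following moves until the tokens meet, or a closed set is found, or $H\geq6$, or $h$ moves of the first kind have been made in a row.
\begin{compactitem}
\item If both tokens are on open states, read $a$.
\item Otherwise choose a token on a state that is not open. If all the states it can reach by revealed transitions are full, they form a closed set. If not, lead it by a shortest revealed path to a state $z$ that is not full. Then, if $z$ is still not full, read a letter whose transition out of $z$ is unrevealed.
\end{compactitem}
\end{algorithm}

Each move starts with $F\leq H\leq5$. So a closed set found in this way has at most $5$ states, and a move of the second kind reads at most $6$ letters. Such a move increases $F$, unless it finds a closed set. Indeed $z$ is not open when the chosen token is on it: if $z$ was open at the start of the move, then the other token was there and has left it. And either $z$ has become full in the meantime, or the last letter increases its degree.

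There are therefore at most $6$ moves of the second kind, and at most $6h+36$ letters in all. Each of the $O(h)$ revealed transitions is a hit with conditional probability $O(h/n)$, so $\proba(H\geq6)=O(h^{12}/n^6)$.

It remains to treat the case where the algorithm ends with $h$ moves of the first kind. Let $(x_1,y_1),\dots,(x_h,y_h)$ be the positions of the tokens at the start of these moves. These $2h$ states are distinct, since each was open at that time and ceased to be so after the move. None belongs to the set $R$ on which $b$ has been revealed, and $\#R=O(h)$.

Reveal the rest of $a$. By Lemma \ref{Tame} we may discard the event that it is not tame. Run Algorithm \ref{Scatter} from these $2h$ roots, with $n/J\leq2^D<2n/J$. Then $q\leq9hn/J=9n/L^{27}$. By Lemma \ref{Poor} with $s=\lfloor h/6\rfloor$, w.o.p.\ at most $h/2$ roots are poor. In that case there are at least
\[ \frac h2\Big(1-\frac2L\Big)2^D\geq\frac{hn}{4J}\]
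pairs $(i,u)$ such that both $(x_i,u)$ and $(y_i,u)$ are leaves.

Given the exploration, the corresponding pairs $(x_i\hat ub,\,y_i\hat ub)$ are independent and uniform in $[n]^2$. By the Cauchy--Schwarz inequality, each is merged by $a^J$ with probability at least $1/\#([n]a^J)\geq J/(3n)$. So one of them is merged with probability at least $1-e^{-h/12}$. The resulting word merges $x$ and $y$, and has length at most $6h+36+2D+1+J\leq2L^{30}$. \qed

\end{document}
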